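# Characters of unitary groups of C\*-algebras and the Enomoto–Izumi conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the indecomposable characters of the identity component of the unitary group of an arbitrary unital C\*-algebra. This lets us settle a conjecture of Enomoto and Izumi on infinite-dimensional simple C\*-algebras. Their formula always holds on the identity component. It holds on the whole unitary group for $\mathcal Z$-stable algebras and algebras of stable rank one, including their open test case, the Jiang–Su algebra $\mathcal Z$. It fails on the whole unitary group of a simple AH algebra. The method is to differentiate a representation into the Lie algebra of affiliated operators studied by Ando and Matsuzawa, and to prove that the differential is automatically controlled by a trace.

## 1. Introduction

Let $A$ be a unital C\*-algebra, $U(A)$ its unitary group with the norm topology, and $U_0(A)$ the identity component. A *character* of a topological group is a continuous, positive definite, conjugation invariant function $\chi$ with $\chi(1)=1$. Extreme characters are called *indecomposable*. They classify finite factor representations up to quasi-equivalence.

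### Previous results

After the work of Voiculescu, Vershik–Kerov and Boyer on $U(\infty)$, and Boyer's study of the CAR algebra [By], Enomoto and Izumi [EI] proved that the indecomposable characters of $U(A)$ are the functions
$$\chi=\psi\prod_{i=1}^p\sigma_i\prod_{j=1}^q\overline{\sigma'_j}\tag{EI}$$
for two classes of infinite-dimensional simple unital algebras:

- AF algebras;
- separable exact algebras of tracial rank zero with torsion-free $K_0$.

Here $\psi$ is a continuous homomorphism to $\mathbb T$, and $\sigma_i,\sigma_j'$ are extremal tracial states. They also classified the characters of the unitary groups of II₁ factors.

In their introduction they propose (EI) as a conjecture for all simple unital C\*-algebras (matrix algebras must be excluded). They leave the Jiang–Su algebra as an open problem and the first test case.

Their method rests on approximation by finite-dimensional subalgebras. So does the recent new proof of the UHF case by Nessonov and Ngo [NN]. I know of no classification for a larger class of simple C\*-algebras.

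### New results

For an extremal tracial state $\sigma$ of $A$, the algebra $N_\sigma=\pi_\sigma(A)''$ is a finite factor. Define the *elementary characters attached to* $\sigma$ as follows.

- If $N_\sigma$ is of type II₁, they are the functions $\sigma^p\bar\sigma^q$ with integers $p,q\ge0$, not both zero.
- If $N_\sigma=M_n(\mathbb C)$, they are the functions $\chi_\lambda\circ\pi_\sigma$. Here $\chi_\lambda$ is the normalized irreducible character of $U(n)$ with a nonzero highest weight $\lambda_1\ge\dots\ge\lambda_n=0$.

**Theorem A.** *Let $A$ be any unital C\*-algebra.*

1. *The indecomposable characters of $U_0(A)$ are exactly the finite products $\delta\chi_1\cdots\chi_k$, $k\ge0$, where $\delta:U_0(A)\to\mathbb T$ is a continuous homomorphism and the $\chi_j$ are elementary characters attached to distinct extremal tracial states. The factorization is unique up to order.*
2. *The indecomposable characters of $U(A)$ are exactly the products $\psi\chi_1\cdots\chi_k$, where the $\chi_j$ are as above and $\psi$ is an indecomposable character of $U(A)$ with $|\psi|=1$ on $U_0(A)$.*

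The factor $\psi$ in (2) comes from a projective representation of the discrete group $U(A)/U_0(A)$.

**Theorem B.**

1. *If $A$ has no finite-dimensional representations, for example if it is simple and infinite-dimensional, then* (EI) *lists the indecomposable characters of $U_0(A)$.*
2. *Suppose in addition that $U(A)/U_0(A)\to K_1(A)$ is injective and $\pi_1(U(A))\to K_0(A)$ is surjective. Then* (EI) *lists the indecomposable characters of $U(A)$.*
3. *There is an infinite-dimensional simple separable unital AH algebra $A$ such that $U(A)$ has an indecomposable character not of the form* (EI).

The additional hypotheses in (2) hold if $A$ is $\mathcal Z$-stable [J] or has stable rank one [R]. For the Jiang–Su algebra, with trace $\sigma$, the indecomposable characters of $U(\mathcal Z)$ are
$$\operatorname{Det}^m\sigma^p\bar\sigma^q\qquad(m\in\mathbb Z,\ p,q\ge0),$$
where $\operatorname{Det}(e^{ia})=e^{i\sigma(a)}$ is the de la Harpe–Skandalis determinant.

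### Method

Ando and Matsuzawa [AM] showed that the operators affiliated with a finite von Neumann algebra $M$ supply a Lie algebra for $U(M)$, and that continuous homomorphisms can be differentiated by product formulas. We apply this idea to a representation of $U_0(A)$. It gives a linear map $\rho$ from $A$ to the affiliated operators, with no integrability known in advance. The main step is the following.

**Theorem C.** *Let $\Pi:U_0(A)\to U(M)$ be a strongly continuous homomorphism whose image generates a von Neumann algebra $M$ with a faithful normal tracial state. Let $\rho$ be its differential. There are orthogonal central projections $z_n\in M$ with sum $1$, and bounded positive traces $\sigma_n$ on $A$, such that*
$$\|z_n\rho(a)\|_2^2\le\sigma_n(a^2)\qquad(a\in A_{sa}).$$

This allows us to pass to $A^{**}$, where projections are plentiful even if $A$ has none besides $0$ and $1$.

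## 2. Preliminaries

Write $G=U_0(A)$. This group is generated by the exponentials $e^{ia}$, $a\in A_{sa}$.

Throughout, $(M,\tau)$ is a von Neumann algebra with a faithful normal tracial state, and $E$ is its center-valued trace. By the GNS construction, every character is $\tau\circ\Pi$ for a strongly continuous representation $\Pi$ generating such an algebra. The character is indecomposable exactly when $M$ is a factor.

We use the following facts.

**Averaging.** If a group $H\subset U(M)$ generates $M$, then $E(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{wxw^*:w\in H\}$, for every $x\in M$. Indeed, the element of least $2$-norm in this hull is central, and $E$ is constant on the hull.

**Independence.** If $P\subset M$ is a factor, then $\tau(xy)=\tau(x)\tau(y)$ for $x\in P$ and $y\in P'\cap M$. This follows from uniqueness of the trace on $P$.

**Affiliated operators.** The closed densely defined operators affiliated with $M$ form a $*$-algebra $\overline M$. Let $\mu_t(x)$, $0<t<1$, be the singular numbers of $x\in\overline M$, and put
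$$L(x)=\tau\log(1+|x|)=\int_0^1\log(1+\mu_t(x))\,dt.$$
By [FK], $L(x+y)\le L(x)+L(y)$, and $L(bxc)\le L(x)$ for contractions $b,c$. The operators with $L(x)<\infty$ form a $*$-algebra $L_{\log}$. The Fuglede–Kadison determinant $\Delta(x)=\exp\tau\log|x|$ is multiplicative on it [HS].

**The noncommutative Grothendieck inequality** [P, H]. For a bounded bilinear form $V$ on a product of C\*-algebras, there are positive functionals $\varphi,\omega$ with
$$|V(a,y)|^2\le\varphi(a^2)\,\omega(y^2)$$
for all self-adjoint $a,y$. In particular, a bounded map $T$ from $A$ to a Hilbert space satisfies $\|Ta\|^2\le\varphi(a^2)$ on $A_{sa}$, for some positive $\varphi$.

**II₁ factors** [EI, Theorem 1.5]. For a II₁ factor $(N,\operatorname{tr})$, the indecomposable characters of $U(N)$ with the strong topology are exactly $\operatorname{tr}^p\overline{\operatorname{tr}}^{\,q}$, $p,q\ge0$.

**The differential.** Let $\Pi:G\to U(M)$ be a strongly continuous homomorphism. For $a\in A_{sa}$, Stone's theorem defines a self-adjoint $\rho(a)\in\overline M$ by
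$$\Pi(e^{ita})=e^{it\rho(a)}.$$
We argue as in [AM, §4]. The sum $\rho(a)+\rho(b)$ is essentially self-adjoint, because $M$ is finite. Apply $\Pi$ to the norm limit $e^{it(a+b)}=\lim_n(e^{ita/n}e^{itb/n})^n$ and use Trotter's formula. This gives $\rho(a+b)=\rho(a)+\rho(b)$ in $\overline M$. So $\rho$ extends to a $*$-preserving complex linear map $A\to\overline M$, and
$$\Pi(g)\rho(a)\Pi(g)^*=\rho(gag^*)\qquad(g\in G).\tag{1}$$

## 3. A convexity inequality

For $x\in L_{\log}$ put $F(x)=\tau\log(1+x^*x)$. Then $F(x)\le2L(x)$, and
$$|F(x+y)-F(x)|\le2L(y).\tag{2}$$
To prove (2), use the normalized trace on $M_2(M)$ and put
$$B_x=\begin{pmatrix}1&-x^*\\x&1\end{pmatrix}.$$
We have $\|B_x^{-1}\|\le1$, $\log\Delta(B_x)=F(x)/2$ and $L(B_{x+y}-B_x)=L(y)$. Now use multiplicativity of $\Delta$ and the bound $\log\Delta(1+w)\le L(w)$.

The function $F$ is not convex. It does, however, satisfy a strong Jensen inequality for the Cauchy distribution $dm(s)=ds/(\pi(1+s^2))$.

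**Lemma 1.** *Let $x,y\in L_{\log}$, and put $b=(1+xx^*)^{-1/2}$ and $c=(1+x^*x)^{-1/2}$. Then*
$$\int_{\mathbb R}F(x+sy)\,dm(s)\ge F(x)+2L(byc).$$

*Proof.* Assume first that $x,y$ are bounded. Put $\alpha=-i\,cx^*yc$ and $\beta=byc$. Since $xc^2x^*=1-b^2$,
$$P(s):=c\bigl(1+(x+sy)^*(x+sy)\bigr)c=(1+is\alpha)^*(1+is\alpha)+s^2\beta^*\beta .$$
Multiplicativity of $\Delta$ gives $\tau\log P(s)=F(x+sy)-F(x)$.

Fix $\varepsilon>0$ and put $Q=(\beta^*\beta+\varepsilon)^{1/2}$. We factor $P(s)+\varepsilon s^2$ by means of a Riccati equation, as is standard in control theory.

*Solving the Riccati equation.* For $t\in[0,1]$ consider
$$X^2+t(X\alpha+\alpha^*X)=Q^2,\qquad X\in M_+ .\tag{3}$$
Any solution satisfies $\|X\|^2\le\|Q\|^2+2\|\alpha\|\|X\|$. It also satisfies $\varepsilon\le\|X\xi\|^2+2\|\alpha\|\|X\xi\|$ for unit vectors $\xi$. Hence $c_0\le X\le c_1$, with positive constants independent of $t$.

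Put $\gamma=t\alpha+X$. Then $X\gamma+\gamma^*X=X^2+Q^2$, so
$$R:=\operatorname{Re}\bigl(X^{1/2}\gamma X^{-1/2}\bigr)=\tfrac12\bigl(X+X^{-1/2}Q^2X^{-1/2}\bigr)\ge c_0/2.\tag{4}$$
Consequently $\|e^{-s\gamma}\|\le(c_1/c_0)^{1/2}e^{-sc_0/2}$ for $s\ge0$.

The derivative in $X$ of the left side of (3) is the map $H\mapsto H\gamma+\gamma^*H$ on $M_{sa}$. Its inverse is $H\mapsto\int_0^\infty e^{-s\gamma^*}He^{-s\gamma}ds$, which is bounded independently of $t$. Since (3) is quadratic, the implicit function theorem continues any positive solution over a $t$-interval of fixed length. Starting with $X=Q$ at $t=0$, we reach a solution at $t=1$. Fix it.

*Computing the integral.* Equation (3) gives
$$P(s)+\varepsilon s^2=(1+is\gamma)^*(1+is\gamma).$$
By (4), the spectrum of $\gamma$ lies in the open right half-plane. Therefore $\log\Delta(1+\zeta\gamma)-\log|1+\zeta|$ is bounded and harmonic on $\operatorname{Re}\zeta\ge0$. Poisson's formula at $\zeta=1$, together with $\int\log|1+is|\,dm=\log2$, gives
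$$\int\tau\log\bigl(P(s)+\varepsilon s^2\bigr)\,dm(s)=2\log\Delta(1+\gamma)\ge2\tau\log(1+R).$$
For the last inequality, note that $1+\gamma$ is similar to $(1+R)^{1/2}(1+iS)(1+R)^{1/2}$ with $S$ self-adjoint, and that $\Delta(1+iS)\ge1$.

Next we use an arithmetic–geometric mean argument (compare [BK]). Put $D_\pm=\frac12(X^{1/2}\pm QX^{-1/2})$. Then
$$R=D_+^*D_++D_-^*D_-,\qquad Q=D_+D_+^*-D_-D_-^*.$$
It follows that
$$\tau\log(1+R)\ge\tau\log(1+D_+^*D_+)=\tau\log(1+D_+D_+^*)\ge\tau\log(1+Q)\ge L(\beta).$$
Letting $\varepsilon\downarrow0$ proves the bounded case.

*Unbounded operators.* Put $x_n=x1_{[0,n]}(|x|)$ and $y_n=y1_{[0,n]}(|y|)$, and define $b_n,c_n$ from $x_n$. By (2), $F(x_n+sy_n)\to F(x+sy)$ for each $s$. These functions of $s$ are dominated by the $m$-integrable function $2L(x)+2L(y)+2\log(1+|s|)$. Also
$$b_ny_nc_n-byc=(b_n-b)y_nc_n+b(y_n-y)c_n+by(c_n-c).$$
Each summand has singular numbers at most $\mu_t(y)$, and the trace of its support tends to $0$. Hence $L(b_ny_nc_n-byc)\to0$, and the inequality passes to the limit. ∎

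## 4. Proof of Theorem C

Let $a,b$ be self-adjoint with $\|a\|+\|b\|<\pi$. The spectrum of $e^{ia}e^{ib}$ lies in $\{e^{it}:|t|\le\|a\|+\|b\|\}$, by the triangle inequality for angles between unit vectors. We may therefore define $a*b=-i\operatorname{Log}(e^{ia}e^{ib})$.

Let $N$ be a finite von Neumann algebra. Call a real linear map $\theta:N_{sa}\to L^2(M)_{sa}$ *admissible* if $\|\theta(a)\|_2^2\le\sigma(a^2)$ for some finite normal trace $\sigma$ on $N$, and
$$e^{i\theta(a)}\theta(b)e^{-i\theta(a)}=\theta(e^{ia}be^{-ia})\quad\text{for all }a,b,\tag{5}$$
$$e^{i\theta(a)}e^{i\theta(b)}=e^{i\theta(a*b)}\quad\text{if }\|a\|+\|b\|<\pi.\tag{6}$$
By (5), if $a$ and $b$ commute, then $\theta(a)$ and $\theta(b)$ commute strongly.

Theorem C is contained in the next proposition.

**Proposition 2.** *Let $\Pi$ be as in Theorem C. Let $N$ be the largest finite central summand of $A^{**}$, and let $a\mapsto\dot a$ be the canonical map $A\to N$. There are orthogonal central projections $z_n\in M$ with sum $1$, and admissible maps $\theta_n:N_{sa}\to L^2(z_nM)$, such that $z_n\rho(a)=\theta_n(\dot a)$ for $a\in A_{sa}$.*

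*Proof.* By exhaustion, it suffices to find one nonzero central projection with this property. We may therefore replace $(M,\Pi,\rho)$ by $(zM,z\Pi,z\rho)$, with the trace renormalized, for a nonzero central projection $z$. We call this *cutting down*, and we do it three times. The letter $C$ denotes constants that may change from line to line.

**Step 1: a weak $L^1$ bound.** This step is an analogue of Nikishin's theorem.

For $u\in G$ put $k(u)=\frac12(1-\operatorname{Re}E\Pi(u))$, a central positive contraction. Choose $r_0>0$ such that $\operatorname{Re}\tau\Pi(v)\ge\frac12$ whenever $\|v-1\|\le r_0$.

We have $1-k(u)=\frac14E(2+\Pi(u)+\Pi(u^*))$. By averaging, $\prod_j(1-k(u_j))$ lies in the closed convex hull of the operators $\Pi(v_1\cdots v_n)$, where each $v_j$ is $1$ or a conjugate of $u_j^{\pm1}$. Hence
$$\sum_j\|u_j-1\|\le r_0\quad\Longrightarrow\quad\tau\Bigl(\prod_j(1-k(u_j))\Bigr)\ge\tfrac12.\tag{7}$$

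Consider the infimum, over finite families in $G$, of
$$\tau\Bigl(\prod_j(1-k(u_j))\Bigr)+\frac2{r_0}\sum_j\|u_j-1\|.$$
The empty family shows that it is at most $1$. For $0<\eta<1$, take a family within $\eta$ of the infimum, and let $h_\eta$ be its product. This family satisfies the hypothesis of (7), so $\tau(h_\eta)\ge\frac12$. Adjoining any $u\in G$ to the family shows that
$$\tau(h_\eta k(u))\le\frac2{r_0}\|u-1\|+\eta.$$

Let $h$ be a weak\* cluster point of $h_\eta$ as $\eta\to0$. It is a central positive contraction with $\tau(h)\ge\frac12$. Cut down by the nonzero projection $1_{[1/4,1]}(h)$. We obtain
$$1-\operatorname{Re}\tau\Pi(u)\le C\|u-1\|\qquad(u\in G).$$

For a self-adjoint contraction $a$, the truncation inequality for characteristic functions now gives
$$\tau\bigl(1_{(s,\infty)}(|\rho(a)|)\bigr)\le\frac s2\int_{-2/s}^{2/s}\bigl(1-\operatorname{Re}\tau(e^{it\rho(a)})\bigr)\,dt\le\frac Cs.$$
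Taking real and imaginary parts, we get $\mu_t(\rho(a))\le C\|a\|/t$ for all $a\in A$.

**Step 2: an $L^1$ bound.** We perturb an almost maximizing unitary, an idea from Haagerup's proof in [H]. Lemma 1 takes the place of convexity. Put
$$\ell(r)=\int_0^1\log(1+r/t)\,dt=(1+r)\log(1+r)-r\log r.$$
Note that $\int_{\mathbb R}\ell(s^2)s^{-2}ds<\infty$.

Choose $\varepsilon\in(0,1]$ with $2\ell(\varepsilon)\le1/16$. By Step 1, a positive multiple $T$ of $\rho$ satisfies $\mu_t(Ta)\le\varepsilon\|a\|/t$. Then $L(Ta)\le\ell(\varepsilon\|a\|)$, and
$$K:=\sup_{u\in G}F(Tu)\le1/16.$$

Fix $0<r<1$. The constants below do not depend on $r$. Choose $u\in G$ such that $x=Tu$ satisfies $F(x)\ge K-r$, and define $b,c$ from $x$ as in Lemma 1.

Let $h\in A$ be a self-adjoint contraction and put $y=T(iuh)$. Since $\|ue^{ish}-u-isuh\|\le s^2$, inequality (2) gives
$$F(x+sy)\le K+2\ell(s^2)\qquad(s\in\mathbb R).$$
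Lemma 1, applied to $x$ and $ry$, yields
$$2L(r\,byc)\le r+2\int\ell(r^2s^2)\,dm(s)\le r+\frac{2r}\pi\int_{\mathbb R}\frac{\ell(s^2)}{s^2}\,ds.$$
Every contraction in $A$ is $u(h_1+ih_2)$ with $h_1,h_2$ self-adjoint contractions. Therefore
$$L\bigl(r\,b\,T(a)\,c\bigr)\le Cr\qquad(\|a\|\le1).\tag{8}$$

We now remove the weights $b,c$ by averaging. Put $d=(1-b)^2+(1-c)^2$. The scalar inequality $(1-(1+t)^{-1/2})^2\le\frac12\log(1+t)$ gives $\tau(d)\le F(x)\le1/16$. So the central projection $z_r=1_{[0,1/8]}(Ed)$ has trace at least $\frac12$.

Fix a self-adjoint contraction $a$, and put
$$Y=rz_rT(a),\qquad Y_0=Y1_{[-1,1]}(Y).$$
Since $\mu_t(Y)\le r/t$, we have
$$L(Y-Y_0)\le\int_0^r\log(1+r/t)\,dt=r\ell(1).$$
Write $w_g=\Pi(g)^*w\Pi(g)$. By (1), and by (8) applied to $gag^*$, we get $L(b_gY_0c_g)\le Cr$ for all $g\in G$. As $b_gY_0c_g$ is a contraction, this implies $\|b_gY_0c_g\|_1\le Cr$.

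For self-adjoint $w\in M$, the Cauchy–Schwarz inequality gives
$$\|Y_0w\|_1=\|wY_0\|_1\le\tau(w^2|Y_0|)^{1/2}\|Y_0\|_1^{1/2}\le2\tau(w^2|Y_0|)+\tfrac18\|Y_0\|_1.$$
Apply this to the decomposition $Y_0=b_gY_0c_g+(1-b_g)Y_0+b_gY_0(1-c_g)$. We get
$$\|Y_0\|_1\le Cr+2\tau(d_g|Y_0|)+\tfrac14\|Y_0\|_1.$$
Averaging over $g$ replaces $d_g$ by $Ed$. By the choice of $z_r$, we have $2\tau(E(d)|Y_0|)\le\frac14\|Y_0\|_1$. Thus $\|Y_0\|_1\le Cr$, that is,
$$\tau\bigl(z_r\,|Ta|\,1_{[0,1/r]}(|Ta|)\bigr)\le C.$$

The projections $z_r$ do not depend on $a$. Let $h'$ be a weak\* cluster point of $z_r$ as $r\to0$. Then $\tau(h')\ge\frac12$, and $\tau(h'|Ta|1_{[0,n]}(|Ta|))\le C$ for all $n$. After cutting down by $1_{[1/4,1]}(h')$, the map $\rho:A\to L^1(M)$ is bounded.

**Step 3: an $L^2$ bound.** The Grothendieck inequality gives positive functionals $\varphi$ on $A$ and $\omega$ on $M$ such that
$$|\tau(\rho(a)y)|^2\le\varphi(a^2)\,\omega(y^2)\qquad(a\in A_{sa},\ y\in M_{sa}).$$
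We may replace $\omega$ by its normal part. Indeed, its singular part vanishes on a net of projections $e_i\uparrow1$, and we can apply the inequality to $e_iye_i$ and pass to the limit.

By (1), the left side is unchanged when we conjugate $a$ by $g$ and $y$ by $\Pi(g)$. So it is at most $\|\varphi\|\|a\|^2\omega(\Pi(g)y^2\Pi(g)^*)$ for every $g$. Averaging gives
$$|\tau(\rho(a)y)|^2\le\|\varphi\|\,\|a\|^2\,\omega(E(y^2)).$$
Cut down by a nonzero central projection on which the density of $\omega\circ E$ with respect to $\tau$ is bounded. Then $\rho:A\to L^2(M)$ is bounded. By the Grothendieck inequality again, there is a new positive functional $\varphi$ with
$$\|\rho(a)\|_2^2\le\varphi(a^2)\qquad(a\in A_{sa}).\tag{9}$$

**Step 4: extension to the bidual.** By (9) and Kaplansky's density theorem, $\rho$ extends linearly to $A^{**}_{sa}$, and (9) persists with $\varphi$ extended normally. On bounded sets the extension is continuous from the $\sigma$-strong topology to $L^2(M)$.

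Identities (5) and (6) hold on $A_{sa}$ because $\Pi$ is a homomorphism. They extend to $A^{**}_{sa}$ by Kaplansky's theorem and the standard estimate $\|e^{ix}-e^{iy}\|_2\le\|x-y\|_2$.

Every unitary in $A^{**}$ is an exponential. So (5) and (9) give
$$\|\rho(a)\|_2^2\le\varphi(ua^2u^*)\qquad(a\in A^{**}_{sa},\ u\in U(A^{**})).\tag{10}$$

The unit of the properly infinite summand of $A^{**}$ is the sum of a sequence of equivalent orthogonal projections. Each partial sum $p_n$ has infinitely many mutually orthogonal unitary conjugates. By (10), $\rho(p_nap_n)=0$. By continuity, $\rho$ vanishes on that summand.

On the finite summand $N$, Dixmier's approximation theorem and (10) give $\|\rho(a)\|_2^2\le\varphi(E_N(a^2))$, where $E_N$ is the center-valued trace. Since $\varphi\circ E_N$ is a finite normal trace, $\rho|_{N_{sa}}$ is admissible. ∎

## 5. Proof of Theorem A

If $f$ is a normal hermitian tracial functional on $N$, then $f(a*b)=f(a)+f(b)$. This follows by differentiating $t\mapsto f(\operatorname{Log}(e^{ia}e^{itb}))$. Hence adding $f(\cdot)1$ to an admissible map gives an admissible map.

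We say that $\theta$ *generates* the von Neumann algebra generated by the unitaries $e^{i\theta(a)}$.

**Lemma 3.** *Let $\theta$ be admissible on $N$, with $\tau\circ\theta=0$, and suppose that it generates a factor $M$. Then $N=N_0\oplus N_1\oplus\dots\oplus N_k$, where $\theta$ vanishes on $N_0$, the algebras $N_1,\dots,N_k$ are factors, and the restrictions of $\theta$ to them generate commuting factors $M_j\ne\mathbb C$.*

*Proof.* For a central projection $z\in N$, let $H_z$ be the group generated by $e^{i\theta(a)}$, $a\in zN_{sa}$, and let $M_z=H_z''$. The algebras $M_z$ and $M_{1-z}$ commute and generate $M$, so both are factors. Put
$$v(z)=\sup\{\|\theta(a)\|_2:a\in zN_{sa},\ \|a\|\le1\}.$$

We claim that either $v(z)=0$ or $v(z)\ge1/(2\pi)$. Let $w=\prod_le^{i\theta(a_l)}\in H_z$. Write $\prod_le^{ia_l}=e^{ia}$ with $a\in zN_{sa}$ and $\|a\|\le\pi$. By (5), $w$ and $e^{i\theta(a)}$ induce the same automorphism of $M$. Thus
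$$\|wxw^*-x\|_2\le2\pi v(z)\|x\|\qquad(x\in M).$$
Averaging over $H_z$ gives $\|x-\tau(x)\|_2\le2\pi v(z)\|x\|$ for $x\in M_z$. If $v(z)\neq0$, then $M_z\ne\mathbb C$, since $\tau\circ\theta=0$. In that case $M_z$ contains a unitary of trace zero, and the claim follows.

For orthogonal central projections $z_1,\dots,z_n$, independence shows that the spaces $\theta(z_jN_{sa})$ are orthogonal in $L^2(M)$. Hence $\sum_jv(z_j)^2\le v(1)^2$. So at most $4\pi^2v(1)^2$ of the numbers $v(z_j)$ are nonzero.

Let $z_0$ be the sum of a maximal orthogonal family of nonzero central projections with $v=0$. The trace bound on $\theta$ gives $v(z_0)=0$. Every nonzero central projection below $1-z_0$ has $v>0$. Therefore $(1-z_0)N$ has finite-dimensional center, and we take $N_0=z_0N$. ∎

**Lemma 4.** *Let $\theta$ be admissible on a finite factor $(N,\operatorname{tr})$, and suppose that it generates a factor $M$. For some $\kappa\in\mathbb R$, the formula*
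$$W(e^{ia})=e^{i\kappa\operatorname{tr}(a)}e^{i\theta(a)}$$
*defines a $\|\cdot\|_2$-continuous homomorphism $W:U(N)\to U(M)$.*

*Proof.* Let $e\in N$ be a projection. By (5), $e^{2\pi i\theta(e)}$ is central in $M$, hence scalar, and it depends only on $\operatorname{tr}(e)$. It is multiplicative on orthogonal sums. In the II₁ case it is also continuous in $\operatorname{tr}(e)$. In either case it therefore equals $e^{-2\pi i\kappa\operatorname{tr}(e)}$ for a fixed real $\kappa$. Replacing $\theta$ by $\theta+\kappa\operatorname{tr}$, we may assume that $e^{2\pi i\theta(e)}=1$ for all projections $e$.

If $e^{ia}=u$, then $a-\operatorname{Arg}u$ is a finite $2\pi\mathbb Z$-linear combination of spectral projections of $a$. So $W(u)=e^{i\theta(a)}$ is well defined. It is multiplicative on commuting unitaries, and
$$\|W(e^{ia})-W(e^{ib})\|_2\le C\|a-b\|_2.$$
If $u_n\to u$ in $2$-norm, choose a branch of the argument whose cut is not an eigenvalue of $u$. Then $\arg u_n\to\arg u$ in $2$-norm. So $W$ is continuous.

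It remains to show that $W(ue^{ib})=W(u)W(e^{ib})$ for $u\in U(N)$ and $\|b\|\le\pi$. Let $n\ge2$ and $v=e^{ib/(2n)}$. By (6), after a rotation by a scalar,
$$W(xv)=W(x)W(v)\tag{11}$$
whenever the spectrum of the unitary $x$ misses an open arc of length $2\pi/n$.

Given any unitary $x$, divide the circle into $n$ equal half-open arcs. One of the corresponding spectral projections of $x$ has trace at most $1/n$. Move the spectrum in this arc to an endpoint. This gives a self-adjoint $c$ commuting with $x$, with $\|c\|_2\le2\pi n^{-3/2}$, such that (11) applies to $xe^{ic}$.

Define $x_0=u$ and $x_{l+1}=x_le^{ic_l}v$, where $c_l$ is chosen in this way for $x_l$. Then
$$W(x_{l+1})=W(x_l)W(e^{ic_l})W(v).$$
After $2n$ steps,
$$\|x_{2n}-ue^{ib}\|_2\le4\pi n^{-1/2},\qquad\|W(x_{2n})-W(u)W(e^{ib})\|_2\le4\pi Cn^{-1/2}.$$
Let $n\to\infty$ and use the continuity of $W$. ∎

### Part (1)

*Every indecomposable character has the stated form.* Let $\chi=\tau\circ\Pi$ with $M$ a factor. By Proposition 2, $\rho(a)=\theta(\dot a)$ with $\theta$ admissible on the finite part $N$ of $A^{**}$.

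Apply Lemma 3 to $\theta-\tau(\theta(\cdot))1$. The factors $N_1,\dots,N_k$ are central summands of $A^{**}$. Hence $N_j=N_{\sigma_j}$ for distinct extremal tracial states $\sigma_j$.

Lemma 4 gives continuous representations $W_j:U(N_j)\to U(M_j)$ that generate the commuting factors $M_j\ne\mathbb C$. Put $\chi_j=\tau\circ W_j\circ\pi_{\sigma_j}$.

- If $N_j$ is of type II₁, then $\chi_j$ is elementary by [EI, Theorem 1.5].
- If $N_j=M_n(\mathbb C)$, then $W_j$ is a multiple of an irreducible representation of dimension greater than one. We multiply $W_j$ by a power of the determinant to make $\chi_j$ elementary.

Define
$$W(g)=\prod_jW_j(\pi_{\sigma_j}(g))\qquad(g\in U(A)).\tag{12}$$
By construction, $\Pi(e^{ia})$ is a scalar multiple of $W(e^{ia})$. Since exponentials generate $G$, we have $\Pi=\delta W$ on $G$ for a continuous homomorphism $\delta:G\to\mathbb T$. Independence gives $\chi=\delta\chi_1\cdots\chi_k$.

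*Every such product is indecomposable.* Each $\chi_j$ comes from an indecomposable character of $U(N_{\sigma_j})$. Let $W_j$ be its GNS representation, which generates a factor $M_j$.

Distinct extremal traces have disjoint GNS representations. By Kaplansky's theorem, the image of $G$ is therefore strongly dense in $\prod_jU(N_{\sigma_j})$. So $\delta\cdot\bigotimes_jW_j\circ\pi_{\sigma_j}$ generates the finite factor $\overline{\bigotimes}_jM_j$. Its character is $\delta\chi_1\cdots\chi_k$.

*Uniqueness.* Suppose that $\delta\prod\chi_j=\delta'\prod\chi_j'$. Allow factors equal to $1$, so that both sides use the same traces. Proposition 2 with $M=\mathbb C$ gives $(\delta'/\delta)(e^{ia})=e^{if(a)}$ for a bounded hermitian tracial functional $f$. The identity
$$\prod_j\chi_j(e^{ia})=e^{if(a)}\prod_j\chi'_j(e^{ia})$$
extends to $A^{**}_{sa}$ by Kaplansky's theorem. For $a\in N_{\sigma_j}$ it reads $\chi_j(e^{ia})=e^{i\kappa\operatorname{tr}(a)}\chi_j'(e^{ia})$, for some real $\kappa$.

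Taking $a=2\pi e$ shows that $\kappa\operatorname{tr}(e)\in\mathbb Z$ for every projection $e$. In type II₁ this forces $\kappa=0$. In type I$_n$ it shows that $\chi_j=\det^m\chi_j'$, and the normalization $\lambda_n=0$ forces $m=0$. So $\chi_j=\chi_j'$ for all $j$. Then $\delta=\delta'$ near $1$, and hence on $G$.

### Part (2)

Let $\widetilde\Pi$ be a representation of $U(A)$ generating a finite factor $\widetilde M$. Let $\Pi$ be its restriction to $G$, and put $M=\Pi(G)''$. For every $g\in U(A)$,
$$\widetilde\Pi(g)\rho(a)\widetilde\Pi(g)^*=\rho(gag^*).$$

Write $\dot g=e^{ib}$ in $N$. By Proposition 2 and (5), the unitary $\sum_nz_ne^{i\theta_n(b)}\in M$ induces the same automorphism of $M$ as $\widetilde\Pi(g)$. So the center of $M$ is central in $\widetilde M$, and $M$ is a factor.

Part (1) now applies to $\Pi$. The unitary $W(g)$ of (12) is a scalar multiple of $e^{i\theta(b)}$. Hence $\Pi'(g)=W(g)^*\widetilde\Pi(g)$ commutes with $M$. It follows that $\Pi'$ is a representation of $U(A)$, and it is scalar on $G$.

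The algebra generated by $\Pi'$ is a factor, because it commutes with $M$ and together they generate $\widetilde M$. Thus $\psi=\tau\circ\Pi'$ is indecomposable. Independence gives $\tau\circ\widetilde\Pi=\psi\chi_1\cdots\chi_k$.

Conversely, let $\psi$ be as in the statement. Its GNS representation $\Pi'$ is scalar on $G$. Let $W=\bigotimes_j W_j\circ\pi_{\sigma_j}$. The restriction of $W\otimes\Pi'$ to $G$ already generates $(\overline{\bigotimes}_jM_j)\otimes1$. So $W\otimes\Pi'$ generates the tensor product of this factor with the factor $\Pi'(U(A))''$. ∎

## 6. Proof of Theorem B

### Part (1)

Every $N_\sigma$ is of type II₁, so this is Theorem A(1).

The Jiang–Su algebra has connected unitary group and a unique tracial state $\sigma$, with $\sigma_*(K_0(\mathcal Z))=\mathbb Z$. A continuous homomorphism $U(\mathcal Z)\to\mathbb T$ must therefore send $e^{ia}$ to $e^{im\sigma(a)}$ for some real $m$. Taking $a=2\pi$ gives $m\in\mathbb Z$. Every integer occurs, by [dHS]. This gives the list in the introduction.

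### Part (2)

By Theorem A(2), it suffices to show that the factor $\psi$ there is a homomorphism. Its GNS representation restricts on $G$ to a scalar homomorphism $\delta$. As above, $\delta(e^{ia})=e^{if(a)}$ for a bounded hermitian tracial functional $f$.

For a piecewise smooth path $\xi$ in $U(M_n(A))$, put
$$D(\xi)=-i\int(\operatorname{Tr}\otimes f)(\xi^{-1}\xi').$$
This quantity is invariant under homotopies with fixed endpoints, and additive under pointwise products [dHS]. If $\xi$ runs from $1$ to $w$ in $U(A)$, subdividing it gives $\delta(w)=e^{iD(\xi)}$.

So $D$ takes values in $2\pi\mathbb Z$ on loops in $U(A)$. Since $\pi_1(U(A))$ maps onto $K_0(A)=\varinjlim\pi_1(U(M_n(A)))$, the same holds for loops in every $U(M_n(A))$.

Let $u,v\in U(A)$. By $K_1$-injectivity, $w=uvu^*v^*$ lies in $G$. The matrix $\operatorname{diag}(w,1,1)$ is the commutator of $\operatorname{diag}(u,u^*,1)$ and $\operatorname{diag}(v,1,v^*)$, and both of these lie in $U_0(M_3(A))$. It is therefore joined to $1$ by a path of commutators, on which $D=0$.

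Comparing this path with a path from $1$ to $w$ in $U(A)$ gives $\delta(w)=1$. So the factor representation of $\psi$ has abelian image, and it is scalar.

### Part (3)

We construct a simple AH algebra $A$ for which $U(A)/U_0(A)$ is nonabelian.

This suffices, for the following reason. A nonabelian discrete group has an indecomposable character that is not a homomorphism. Otherwise, by Krein–Milman, its regular character would equal $1$ on all commutators. Pull such a character back to $U(A)$. It is indecomposable and equals $1$ on $G$. If it had the form (EI), then $p+q>0$, and some tracial state would have modulus one on $G$. That state would be multiplicative, which is impossible for a simple algebra $A\ne\mathbb C$.

The inductive system is of the kind introduced by Villadsen [V]. We start from the noncommutativity of the group $[S^1\times S^3,U(2)]$ (see [Bo]). We detect it by a Chern class, in the spirit of [HK], and show that it survives modulo $2$ at every stage.

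**The algebra.** Put
$$n_k=2^{k+1},\qquad Y_k=\prod_{0\le j<k}\mathbb{CP}^{n_j},\qquad X_k=S^1\times S^3\times Y_k.$$
Let $\mathcal L_j$ be the tautological line bundle on $\mathbb{CP}^{n_j}$. We omit pullbacks along coordinate projections from the notation.

Choose $x_k\in X_k$ so that, for each $j$, the projections of the points $x_k$, $k\ge j$, are dense in $X_j$. Define Hermitian bundles $\mathcal E_k$ of rank $n_k$ over $X_k$ by
$$\mathcal E_0=\mathbb C^2,\qquad\mathcal E_{k+1}=\mathcal E_k\oplus\bigl((\mathcal E_k)_{x_k}\otimes\mathcal L_k\bigr).$$
Let $A_k$ be the algebra of continuous sections of $\operatorname{End}\mathcal E_k$. Let $A=\varinjlim A_k$, with the unital injective connecting maps
$$h\longmapsto h\oplus(h(x_k)\otimes1).$$

The image of a nonzero element of $A_j$ is nonzero at some $x_k$. Its image in $A_{k+1}$ then vanishes nowhere, and so is full. Hence $A$ is simple.

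We have $\mathcal E_k=\mathbb C^2\oplus\mathcal F_k$, where $\mathcal F_k\cong\bigoplus_{j<k}\mathcal L_j^{\oplus n_j}$ has rank $n_k-2$. Its top Chern class is $\prod_{j<k}c_1(\mathcal L_j)^{n_j}$, which generates the top integral cohomology of $Y_k$.

**Two noncommuting components.** Identify $S^3$ with $SU(2)$, and define $u,v\in U(A_0)$ by
$$u(z,w)=\operatorname{diag}(z,1),\qquad v(z,w)=w.$$
Their images in $A_k$ are homotopic to $u\oplus1$ and $v\oplus1$, since the other summands are constant unitary matrices.

Suppose that their classes commute in $U(A)/U_0(A)$. Then they commute in $U(A_k)/U_0(A_k)$ for some $k$. Fix this $k$ and drop it from the notation.

Glue the mapping tori of $u\oplus1$ and $v\oplus1$ to get a bundle over $X\times(S^1\vee S^1)$. Because the commutator is null-homotopic, this bundle extends to a bundle $\mathcal V$ of rank $n$ over $X\times\mathbb T^2$. We show that $c_{n+1}(\mathcal V)\ne0$, which is a contradiction. All cohomology groups below are torsion-free.

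Let $a\in H^1(S^1)$ and $b\in H^3(S^3)$ be generators. Let $s_1,s_2\in H^1(\mathbb T^2)$ be the standard generators, and put $t=s_1s_2$. Let $\mathcal V_u$ and $\mathcal V_v$ be the rank two mapping tori of $u$ and $v$, taken along the first and second circle of $\mathbb T^2$ respectively. With suitable signs for $a$ and $b$,
$$c(\mathcal V_u)=1+as_1,\qquad c(\mathcal V_v)=1+bs_2.$$

The class $[\mathcal V]-[\mathcal V_u]-[\mathcal V_v]+2-[\mathcal F]$ restricts to zero on both copies of $X\times S^1$. By the Künneth theorem it equals $\eta\beta$, where $\eta\in K^0(X)$, and $\beta\in K^0(\mathbb T^2)$ has $\operatorname{ch}\beta=t$. Since $t^2=0$, Newton's identities give
$$c(\mathcal V)=(1+as_1)(1+bs_2)\,c(\mathcal F)\Bigl(1+t\sum_{j\ge0}(-1)^jj!\operatorname{ch}_j\eta\Bigr).$$

Since $K^1(Y)=0$, the Künneth theorem also gives
$$\operatorname{ch}\eta=\operatorname{ch}\eta_0+ab\operatorname{ch}\eta_1,\qquad\eta_0,\eta_1\in K^0(Y).$$
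The coefficient of $abt$ in $c(\mathcal V)$ is therefore the following element of $H^*(Y)$:
$$c(\mathcal F)\Bigl(\pm1+\sum_{j\ge2}(-1)^j\,j(j-1)\cdot(j-2)!\operatorname{ch}_{j-2}\eta_1\Bigr).$$

The classes $(j-2)!\operatorname{ch}_{j-2}\eta_1$ are integral, and $j(j-1)$ is even. So this coefficient is congruent to $c(\mathcal F)$ modulo $2$. In particular, its component of degree $2(n-2)$ is nonzero.

Since $abt$ has degree $6$, we conclude that $c_{n+1}(\mathcal V)\ne0$. This is impossible for a bundle of rank $n$. Hence $U(A)/U_0(A)$ is nonabelian. ∎

## References

- [AM] H. Ando and Y. Matsuzawa, *Lie group–Lie algebra correspondences of unitary groups in finite von Neumann algebras*, Hokkaido Math. J. 41 (2012).
- [BK] R. Bhatia and F. Kittaneh, *On the singular values of a product of operators*, SIAM J. Matrix Anal. Appl. 11 (1990).
- [Bo] R. Bott, *A note on the Samelson product in the classical groups*, Comment. Math. Helv. 34 (1960).
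- [By] R. P. Boyer, *Characters and factor representations of the unitary group of the CAR-algebra*, J. Operator Theory 30 (1993), 315–328.
- [dHS] P. de la Harpe and G. Skandalis, *Déterminant associé à une trace sur une algèbre de Banach*, Ann. Inst. Fourier 34 (1984).
- [EI] T. Enomoto and M. Izumi, *Indecomposable characters of infinite dimensional groups associated with operator algebras*, J. Math. Soc. Japan 68 (2016), 1231–1270; arXiv:1308.6329.
- [FK] T. Fack and H. Kosaki, *Generalized s-numbers of τ-measurable operators*, Pacific J. Math. 123 (1986).
- [H] U. Haagerup, *The Grothendieck inequality for bilinear forms on C\*-algebras*, Adv. Math. 56 (1985).
- [HK] H. Hamanaka and A. Kono, *On [X,U(n)] when dim X is 2n*, J. Math. Kyoto Univ. 43 (2003).
- [HS] U. Haagerup and H. Schultz, *Brown measures of unbounded operators affiliated with a finite von Neumann algebra*, Math. Scand. 100 (2007).
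- [J] X. Jiang, *Nonstable K-theory for Z-stable C\*-algebras*, arXiv:math/9707228.
- [NN] N. Nessonov and N. T. S. Ngo, *Indecomposable characters of the wreath product of a torus by the infinite block-diagonal symmetric group*, arXiv:2609.25275.
- [P] G. Pisier, *Grothendieck's theorem for noncommutative C\*-algebras, with an appendix on Grothendieck's constants*, J. Funct. Anal. 29 (1978).
- [R] M. A. Rieffel, *The homotopy groups of the unitary groups of non-commutative tori*, J. Operator Theory 17 (1987).
- [V] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).
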